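\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=30mm, right=30mm]{geometry}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{lem}[df]{Lemma}
\newtheorem{prop}[df]{Proposition}
\newtheorem{rem}[df]{Remark}
\newtheorem{assum}[df]{Assumption}
\newtheorem*{claim}{Claim}
\newtheorem*{thmA}{Theorem A}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\Ad}{\operatorname{Ad}}
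\newcommand{\rk}{\operatorname{rank}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\oD}{\overline{\Delta}}

\title{\bf Boundary amenability and Connes' rigidity conjecture for lattices in product groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove Connes' rigidity conjecture for all irreducible lattices with property (T) in products of at least two noncompact simple Lie groups with trivial center. The II$_1$ factor of such a lattice determines it among all countable groups and has trivial fundamental group. This applies to $\mathrm{PSL}_n(\mathcal O_K)$ for every $n\geq 3$ and every number field $K$ that is neither $\mathbb Q$ nor imaginary quadratic. The main tool is a boundary amenability argument that controls real rank.
\end{abstract}

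\section{Introduction}

Our starting point is Ozawa's method for deriving rigidity from boundary amenability \cite{Oz04,BO08}, in the form given by Hasegawa, Isono and Kanda \cite{HIK21}. It uses functions on a group $\Gamma$ with two properties. Under left translations they behave like functions on an amenable $\Gamma$-space (\emph{equivariance}). Under right translations they are invariant, up to an error that is small relative to some family of subsets (\emph{commutativity}). Such functions almost commute with the right action of all of $L\Gamma$, so they give information on subalgebras that are unrelated to the group basis. In \cite{HIK21} the family of subsets need not come from subgroups.

We apply this method to lattices of higher rank, where the relevant subsets are neighborhoods of the walls of a Weyl chamber. The motivation is Connes' conjecture that an ICC group with property (T) is determined by its group factor \cite{Co82}. The first groups for which this was verified are the wreath-like products of \cite{CIOS23}, and the conjecture has recently turned out to be false in general, see \cite{Zh26}. For lattices of higher rank, the central examples, we know of no case settled in the literature.

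By a \emph{simple group} we mean a connected noncompact simple Lie group with trivial center.

\begin{thmA}
Let $G=G_1\times\cdots\times G_m$, $m\geq 2$, be a product of simple groups with property $\rm(T)$, and let $\Gamma<G$ be an irreducible lattice. Let $\Lambda$ be any countable group, $t>0$, and $\pi\colon L\Lambda\to (L\Gamma)^t$ a $*$-isomorphism. Then $t=1$, and there are an isomorphism $\delta\colon\Lambda\to\Gamma$, a character $\chi\colon\Lambda\to\mathbb T$ and a unitary $w\in L\Gamma$ such that
$$\pi(v_\lambda)=\chi(\lambda)\,w^*u_{\delta(\lambda)}w\qquad(\lambda\in\Lambda).$$
\end{thmA}

Here $u_\gamma$ and $v_\lambda$ are the canonical unitaries. Thus $\Gamma$ is W$^*$-superrigid in the sense of \cite{IPV13}, the fundamental group of $L\Gamma$ is trivial, and all automorphisms of $L\Gamma$ are known. Examples are $\mathrm{PSL}_n(\Z[\sqrt2])$ for all $n\geq3$, and more generally $\mathrm{PSL}_n(\mathcal O_K)$ whenever the number field $K$ has at least two infinite places. Lattices in a single simple group, such as $\mathrm{PSL}_n(\Z)$, are not covered.

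We work with von Neumann couplings, introduced by Ishan, Peterson and Ruth \cite{IPR19}. The proof has three parts.
\begin{itemize}
\item (Section \ref{sec-rank}) Boundary amenability gives an inequality between real ranks for commuting actions on a semifinite von Neumann algebra.
\item (Section \ref{sec-coupling}) By this inequality, an irreducible self-coupling of $G$ respects the product decomposition. The pieces attached to the factors $G_j$ turn out to be commutative.
\item (Section \ref{sec-app}) An isomorphism as in Theorem A produces such a self-coupling. Following an idea of Furman \cite{Fu99}, we extract from it a homomorphism $\Lambda\to G$, and then $\delta,\chi,w$.
\end{itemize}

\tableofcontents

\section{Preliminaries}

All von Neumann algebras have separable predual, and $\Tr$ denotes a faithful normal semifinite trace. Acting groups are second countable, locally compact and unimodular. Actions are continuous and trace preserving, and we use the same letter for the unitary representation on $L^2$. Left and right multiplication on $L^2$ are denoted by $\ell$ and $r$.

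\subsection{Proper actions}

Let $\alpha$ be an action of $G$ on $(\cQ,\Tr)$. For $y\geq 0$ put $\Av_G(y)=\int_G\alpha_g(y)\,dg$, an element of the extended positive part of $\cQ^G$. We call $\alpha$ \emph{proper} if $\Av_G(e)=1$ for some positive operator $e$ affiliated with $\cQ$. In that case put $\Tr^G(x)=\Tr(e^{1/2}xe^{1/2})$ for $x\in\cQ^G_+$. Inserting $1=\Av_G(e)$ gives
$$\Tr(x^*yx)=\Tr^G(x^*\Av_G(y)x)\qquad(x\in\cQ^G,\ y\geq0).$$
It follows that $\Tr^G$ is a faithful normal semifinite trace, that it does not depend on $e$, and that $\Tr^G\circ\Av_G=\Tr$. In particular it is preserved by every action commuting with $\alpha$. If $G=G'\times G''$, then $G'$ acts properly on $\cQ$, $G''$ acts properly on $\cQ^{G'}$, and $\Tr^G=(\Tr^{G'})^{G''}$.

\begin{lem}\label{lem-free}
Let $P\colon L^\infty(G)\to\cQ$ be a normal unital $*$-homomorphism, equivariant for left (or right) translations. Then $\alpha$ is proper, and $x\otimes y\mapsto P(x)y$ defines a unitary $L^2(G)\otimes L^2(\cQ^G)\to L^2(\cQ)$. In particular $P$ is onto if $\cQ^G=\C$.
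\end{lem}
\begin{proof}
Since $\Av_G(P(x))=\int x$, the action is proper and the map is isometric. By Mackey's theorem, $P$ and $\alpha$ generate a copy of $\B(L^2(G))$ on $L^2(\cQ)$. The rank one operator given by $x,x'\in C_c(G)$ acts as $z\mapsto P(x)\Av_G(P(x')z)$, so its range lies in the range of our isometry. Such operators span a strongly dense subspace of $\B(L^2(G))$.
\end{proof}

\begin{lem}\label{lem-fid}
Let $\zeta_1,\zeta_2$ be vectors in a multiple of $L^2(\cQ)$, and let $d_i\in L^1(\cQ)$ be the density of the functional $x\mapsto\langle \ell(x)\zeta_i,\zeta_i\rangle$. If $a$ is a contraction commuting with $\ell(\cQ)$, then
$$|\langle\zeta_1,a\zeta_2\rangle|^2\leq\|\zeta_1\|\,\|\zeta_2\|\,\langle d_1^{1/2},d_2^{1/2}\rangle.$$
\end{lem}
\begin{proof}
Write $\zeta_i=V_id_i^{1/2}$ with left $\cQ$-linear partial isometries $V_i$. Then $V_1^*aV_2$ is right multiplication by a contraction, so $|\langle\zeta_1,a\zeta_2\rangle|\leq\|d_1^{1/2}d_2^{1/2}\|_1$. Apply H\"older's inequality with exponents $4,2,4$ to $d_1^{1/4}(d_1^{1/4}d_2^{1/4})d_2^{1/4}$.
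\end{proof}

\subsection{Simple groups}

Let $G$ be a simple group with maximal compact subgroup $K$, simple restricted roots $\Pi$ and Cartan projection $\kappa$. For $\Theta\subset\Pi$, let $P_\Theta$ be the standard parabolic subgroup whose Levi subgroup has simple roots $\Pi\setminus\Theta$. Let $D_\Theta<P_\Theta$ be the product of $K\cap P_\Theta$ and the solvable radical. It is amenable. The fibers of $G/D_\Theta\to G/P_\Theta$ are copies of the symmetric space of the Levi subgroup, and $G$ permutes them isometrically. Each fiber meets the orbit $KD_\Theta$ in exactly one point, its \emph{base point}. We use the following known facts.

\begin{itemize}
\item[(F1)] For fixed $g,h\in G$, the difference $\kappa(gxh)-\kappa(x)$ is bounded in $x$. The maximal Satake compactification of $G/K$ is the disjoint union of the orbits $G/D_\Theta$ \cite{GJT98}. Suppose $x_nK$ converges in it. Then the limit lies in $G/D_\Theta$, where $\Theta=\{\chi\in\Pi\mid\chi(\kappa(x_n))\to\infty\}$. Its distance to the base point of its fiber is bounded in terms of $\lim\chi(\kappa(x_n))$, $\chi\notin\Theta$. For $g\in G$, all limit points of $x_ngK$ lie in the same fiber.
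\item[(F2)] A discrete subgroup $\Delta<G$ acts amenably on $G/D_\Theta$ \cite[Section 5.4]{BO08}. That is, there are continuous maps $\nu_n\colon G/D_\Theta\to\Prob(\Delta)$ with $\|\nu_n(gy)-g\nu_n(y)\|_1\to0$ for all $g\in\Delta$ and all $y$.
\item[(F3)] Suppose $G$ has property (T) and $\beta$ is a unitary representation without nonzero invariant vectors. Then a tensor power of $\beta$ is contained in a multiple of the regular representation \cite{Cow79}. Let $T<G$ be a closed connected semisimple subgroup, let $a\in T$ generate an unbounded subgroup, and let $\mu^{(n)}$ be the law of $ka^nk'$ for independent Haar distributed $k,k'$ in a maximal compact subgroup of $T$. By Jensen's inequality, a fixed power of $\|\beta(\mu^{(n)})\|$ is at most $\|\lambda_T(\mu^{(n)})\|$ \cite{Ne98}. The latter is the Harish-Chandra function of $T$ at $a^n$. Hence $\|\beta(\mu^{(n)})\|\to0$.
\end{itemize}

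\begin{lem}\label{lem-conj}
The following statements hold for a simple group $G$.
\begin{enumerate}
\item Every finite conjugation invariant measure on $G$ is concentrated at $1$.
\item Let $\pi$ be a unitary representation of $G$ on a separable Hilbert space, and let $E$ be a spectral measure on $G$ with values in $\pi(G)''$. If $\pi(g)E(B)\pi(g)^*=E(gBg^{-1})$ for all $g$ and $B$, then $E$ is concentrated at $1$.
\end{enumerate}
\end{lem}
\begin{proof}
1. View $G$ as a group of matrices. The orbits of a unipotent one-parameter subgroup acting by conjugation are polynomial, so its recurrent points are fixed. Finitely many such subgroups generate $G$. By Poincar\'e recurrence almost every point is central.

2. Since $G$ is of type I, the central decomposition of $\pi$ reduces us to the case that $\pi$ is irreducible. The measure class of $E$ is then ergodic. Conjugacy classes are locally closed, so $E$ is carried by one class $O$, and its measure class is the smooth one. Suppose $O\neq\{1\}$. Then $O$ is a connected unbounded manifold. Let $\varphi(g)$ be the squared Hilbert--Schmidt norm of $\Ad g$ for a $K$-invariant inner product. It is analytic and nonconstant on $O$, so its level sets are null, and $\int\varphi\,dE$ has no eigenvector. But this operator commutes with $\pi(K)$, whose isotypic components are finite dimensional by Harish-Chandra's admissibility theorem. This is a contradiction.
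\end{proof}

\section{Boundary amenability and real rank}\label{sec-rank}

\subsection{Basic setting}

\begin{assum}\label{assum-rank}\upshape
Let $\Delta$ be a lattice in a simple group $G$, and let $H$ be a finite product of simple groups $H_i$ with property (T). Let $\alpha$ and $\beta$ be commuting actions of $\Delta$ and $H$ on $(\cQ,\Tr)$ with the following properties.
\begin{itemize}
\item (Fundamental domain) There is a projection $e\in\cQ$ with $\Tr(e)=1$ such that the projections $e_x:=\alpha_x(e)$, $x\in\Delta$, sum to $1$.
\item (No invariant vectors) No $H_i$ fixes a nonzero vector in $L^2(\cQ)$.
\end{itemize}
\end{assum}

This section is devoted to the following theorem.

\begin{thm}\label{thm-rank}
Under Assumption \ref{assum-rank}, we have $\rk_{\mathbb R}H\leq\rk_{\mathbb R}G$.
\end{thm}

We will go to infinity in $H$ in several steps and show that each step makes one more simple root of $G$ infinite.

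Put $N=\cQ^\Delta$ and $\tau=\Tr^\Delta$, a tracial state. Let $\oD$ be the Stone--\v Cech compactification of $\Delta$. Define a $\Delta$-equivariant map and probability measures on $\Delta$ by
$$\theta\colon C(\oD)=\ell^\infty(\Delta)\to\cQ,\quad\theta(\varphi)=\sum_x\varphi(x)e_x;\qquad\mu_h(\varphi)=\Tr\big(e\,\beta_h\theta(\varphi)\big)\quad(h\in H).$$
For a subgroup $S<H$, an \emph{$S$-limit} is a map in the point-ultraweak closure of the maps $\beta_h\theta$ with $h$ centralizing $S$. An $S$-limit $\Psi$ is ucp and $\Delta$-equivariant. We extend it to bounded Baire functions on $\oD$ by integration.

\begin{lem}[Commutativity]\label{lem-comm}
The following statements hold.
\begin{enumerate}
\item If $\Psi$ is an $S$-limit and $\varphi$ is a bounded Baire function that is invariant under right translations, then $\Psi(\varphi)\in\cQ^S$.
\item Let $C\subset H$ be compact and $\varepsilon>0$. There are a finite set $F\subset\Delta$ and $\varepsilon'>0$ with the following property. If $\|\varphi\|_\infty\leq1$ and left and right translations by elements of $F$ move $\varphi$ by at most $\varepsilon'$ in norm, then
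$$|\mu_{khk'}(\varphi)-\mu_h(\varphi)|\leq\varepsilon\qquad(h\in H,\ k,k'\in C).$$
\end{enumerate}
\end{lem}
\begin{proof}
Write $\varphi^g=\varphi(\,\cdot\,g)$. Let $k\in H$, let $F\subset\Delta$ be finite and $\|\varphi\|_\infty\leq1$. Let $\xi\in L^2(\cQ)$ satisfy $\Av_\Delta(\xi\xi^*)\leq1$. We first show that
\begin{equation}\label{eq-comm}
|\langle(\theta(\varphi)-\beta_k\theta(\varphi))\xi,\xi\rangle|\leq2\mu_k(\Delta\setminus F)^{1/2}+\sum_{g\in F}\langle\theta(|\varphi-\varphi^g|^2)\xi,\xi\rangle^{1/2}.
\end{equation}
The operators $T_g=\sum_xe_x\beta_k(e_{xg})$ are contractions in $N$. Put $T=\sum_{g\in F}T_g$. Since $eT_g=e\beta_k(e_g)$, we have $\tau((1-T)(1-T)^*)=\mu_k(\Delta\setminus F)$. The condition on $\xi$ gives $\|\xi\|\leq1$, and it bounds $\|(1-T)\xi\|$ and $\|(1-T)^*\xi\|$ by $\mu_k(\Delta\setminus F)^{1/2}$. Now \eqref{eq-comm} follows from the identity
$$\theta(\varphi)T_g-T_g\,\beta_k\theta(\varphi)=\theta(\varphi-\varphi^g)T_g.$$

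1. Let $k\in S$. The condition on $\xi$ is preserved by $\beta$, so \eqref{eq-comm} holds with $\beta_h\theta$ in place of $\theta$ whenever $h$ commutes with $k$. Hence it holds for $\Psi$, and by dominated convergence for Baire functions. For right invariant $\varphi$ the last sum vanishes, and we let $F$ increase to $\Delta$. Multiples of the admissible vectors $\xi$ are dense, since they include $\theta(1_{F'})z$ for finite $F'$ and $z\in\cQ\cap L^2(\cQ)$.

2. The measures $\mu_k$, $k\in C\cup C^{-1}$, are uniformly tight by continuity. So \eqref{eq-comm} with $\xi=\beta_{h^{-1}}(e)$ compares $\mu_{hk'}$ with $\mu_h$. For multiplication on the left, use $\mu_{h^{-1}}(x)=\mu_h(x^{-1})$.
\end{proof}

\subsection{Boundary strata}

For $\chi\in\Pi$, extend $x\mapsto\chi(\kappa(x))$ to a continuous function $\chi\colon\oD\to[0,\infty]$. For $\Theta\subset\Pi$ and $L>0$, put
\begin{align*}
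Z_\Theta&=\{\omega\in\oD\mid\chi(\omega)=\infty\text{ exactly for }\chi\in\Theta\},\\
B_{\Theta,L}&=\{\omega\in Z_\Theta\mid\chi(\omega)\leq L\text{ for all }\chi\notin\Theta\}.
\end{align*}
The Baire sets $Z_\Theta$ partition $\oD$ and are invariant under left and right translations. In general there is no map $Z_\Theta\to\Prob(\Delta)$ that is both almost left equivariant and right invariant. We use two maps instead, one with each property, which overlap on $B_{\Theta,L}$.

\begin{lem}[Equivariance]\label{lem-equiv}
Given $\Theta$ and $L$, there are $c\geq1$ and Baire maps $m_n,m_n^0\colon\oD\to\ell^1(\Delta)^+$ such that, for all $\omega\in\oD$ and $g\in\Delta$:
\begin{enumerate}
\item $\|m_n(\omega)\|_1\leq c$ and $\|m_n(g\omega)-g\,m_n(\omega)\|_1\to0$;
\item $\|m^0_n(\omega)\|_1\leq1$ and $m_n^0(\omega g)=m_n^0(\omega)$;
\item $m_n(\omega)\geq m_n^0(\omega)$ and $\|m_n^0(\omega)\|_1=1$ if $\omega\in B_{\Theta,L}$.
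\end{enumerate}
\end{lem}
\begin{proof}
By (F1), $x\mapsto xK$ extends to a left equivariant map $b\colon Z_\Theta\to G/D_\Theta$. The base point $o(\omega)$ of the fiber of $b(\omega)$ is right invariant, and on $B_{\Theta,L}$ its distance to $b(\omega)$ is at most some $L'$. Normalize the Riemannian volume on the fibers so that unit balls have volume one (use counting measure if the fibers are points). Take $\nu_n$ as in (F2). Let $m_n^0(\omega)$ be the integral of $\nu_n$ over the ball of radius $1$ around $o(\omega)$. Let $m_n(\omega)$ be its integral over the ball of radius $L'+1$ around $b(\omega)$. Set both maps to zero outside $Z_\Theta$.
\end{proof}

\begin{lem}\label{lem-main}
Let $S<H$ be a closed subgroup, $\Psi$ an $S$-limit, and $c$ as in Lemma \ref{lem-equiv}. Put $p(s)=\Tr(\beta_s(e)\Psi(1_{B_{\Theta,L}}))$. Then every probability measure $\mu$ on $S$ satisfies
$$\int_Sp(s)^2\,d\mu(s)\leq c\,\|\beta(\mu)\|.$$
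\end{lem}
\begin{proof}
Let $\cK\supset L^2(\cQ)$ be the Stinespring space of $\Psi$. It is spanned by vectors $\varphi\otimes x$, with $\varphi$ bounded Baire and $x\in L^2(\cQ)$, and
$$\langle\varphi\otimes x,\psi\otimes y\rangle=\langle\Psi(\overline\psi\varphi)x,y\rangle.$$
Baire functions act on $\cK$ by multiplication. The group $\Delta$ acts diagonally by unitaries $u_g$, and these commute with the right action $r$ of $N$.

Let $\cK_0\subset\cK$ be the closed span of the vectors with $\varphi$ right invariant. It is invariant under $u$ and $r$. By Lemma \ref{lem-comm}, $S$ acts on $\cK_0$ by unitaries $U_s=1\otimes\beta_s$. On right invariant functions $\Psi$ takes values in $\cQ^S$, so Paschke's structure theorem for Hilbert modules \cite{Pa73} provides $x_i(\varphi)\in\cQ^S$ with $\Psi(\overline\psi\varphi)=\sum_ix_i(\psi)^*x_i(\varphi)$. The map $\varphi\otimes x\mapsto(x_i(\varphi)x)_i$ embeds $\cK_0$ in a multiple of $L^2(\cQ)$. It carries $U_s$ to $\beta_s$ and preserves $r$. We fix this embedding.

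For a bounded Baire map $m\colon\oD\to\ell^1(\Delta)^+$, define
$$V_m\colon\cK\to\ell^2(\Delta)\otimes\cK,\qquad V_m\zeta=\sum_{\gamma\in\Delta}\delta_\gamma\otimes u_\gamma^{-1}\big(m(\cdot)(\gamma)^{1/2}\zeta\big).$$
This operator commutes with $r(N)$, and $V_m^*V_{m'}$ is multiplication by $\sum_\gamma(m(\cdot)(\gamma)m'(\cdot)(\gamma))^{1/2}$. Also
$$\|V_mu_g\zeta-(\lambda_g\otimes1)V_m\zeta\|^2\leq\big\langle\|m(g\,\cdot)-g\,m(\cdot)\|_1\,\zeta,\zeta\big\rangle.$$
Write $V_n$ and $V_n^0$ for the operators given by $m_n$ and $m_n^0$. Then $\eta_n:=V_n^0e$ lies in $\ell^2(\Delta)\otimes\cK_0$, and $(1\otimes U_s)\eta_n=V_n^0\beta_s(e)$. Let $\eta_n'$ be the orthogonal projection of $V_ne$ onto $\ell^2(\Delta)\otimes\cK_0$. Let $d_n,d_n'\in L^1(\cQ)$ be the densities of $\eta_n,\eta'_n$ for our embedding.

\begin{claim}
For every $s\in S$, we have $p(s)^2\leq c^{1/2}\liminf_n\langle\beta_s(d_n^{1/2}),d_n'^{1/2}\rangle$.
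\end{claim}
\begin{proof}
By Lemma \ref{lem-free}, $u$ and $r$ make $L^2(\cQ)$ the standard representation of $L\Delta\ovt N^{\rm op}$, with trace vector $e$. The projection $\beta_s(e)$ is also a fundamental domain, so it implements the same trace. Hence it is the image of $e$ under a unitary of this algebra. Let $\varepsilon>0$. By Kaplansky's theorem there is a finite sum $a=\sum_g\lambda_g\otimes r(y_g)$ of norm at most one, with $y_g\in N$, such that
$$\Big\|\sum_gu_gr(y_g)e-\beta_s(e)\Big\|\leq\varepsilon.$$
Item 1 of Lemma \ref{lem-equiv} and dominated convergence give $\limsup_n\|aV_ne-V_n\beta_s(e)\|\leq c^{1/2}\varepsilon$. Item 3 gives $\langle V_n^0\beta_s(e),V_n\beta_s(e)\rangle\geq p(s)$. Since $a$ reduces $\ell^2(\Delta)\otimes\cK_0$, we obtain
$$p(s)\leq c^{1/2}\varepsilon+\liminf_n|\langle(1\otimes U_s)\eta_n,a\eta_n'\rangle|.$$
In our embedding, $a$ is a contraction commuting with $\ell(\cQ)$, and $(1\otimes U_s)\eta_n$ has density $\beta_s(d_n)$. Apply Lemma \ref{lem-fid} and let $\varepsilon\to0$.
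\end{proof}

We have $\|d_n^{1/2}\|\leq1$ and $\|d_n'^{1/2}\|\leq c^{1/2}$. Integrating the claim and using Fatou's lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rank}]
Put $q=\rk_{\mathbb R}H$. Removing the simple roots of $H$ one at a time gives closed connected semisimple subgroups $H=S_0\supset S_1\supset\cdots\supset S_q=\{1\}$, generated by the root groups of the successive Levi subgroups. For $0\leq l<q$, choose an element $a_l\neq1$ in the connected split torus of a simple factor $T_l$ of $S_l$ such that $a_l$ centralizes $S_{l+1}$. Each $T_l$ lies in some $H_i$. Along a free ultrafilter, define
$$\Psi_0=\theta,\qquad\Psi_{l+1}=\lim_n\beta_{a_l^n}\Psi_l.$$
Then $\Psi_l$ is an $S_l$-limit. We show by induction that $\Psi_l$ is carried by $Z_{\geq l}:=\bigcup_{|\Theta|\geq l}Z_\Theta$. For $l=q$ this gives $q\leq|\Pi|$, as required.

The case $l=0$ is trivial. Assume the statement for $l$, and fix $\Theta$ with $|\Theta|\leq l$ and $\varepsilon>0$. Consider the continuous functions
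$$\varphi_L=\prod_{\chi\notin\Theta}\max\{0,1-\chi/L\}.$$
They increase with $L$ and tend to $1$ on $Z_\Theta$. On $Z_{\geq l}$ they satisfy $\varphi_L\leq1_{B_{\Theta,L}}$. By (F1), a fixed left or right translation moves $\varphi_L$ by $O(1/L)$.

Let $k,k'$ range over a maximal compact subgroup of $T_l$. If $h$ centralizes $S_l$, then $ka_l^nk'h=k(a_l^nh)k'$. So item 2 of Lemma \ref{lem-comm} shows that, for all large $L$ and all $n,k,k'$,
$$\Tr\big(e\,\beta_{a_l^n}\Psi_l(\varphi_L)\big)\leq\varepsilon+\Tr\big(e\,\beta_{ka_l^nk'}\Psi_l(\varphi_L)\big)\leq\varepsilon+p\big((ka_l^nk')^{-1}\big).$$
Here $p$ is the function of Lemma \ref{lem-main} for $\Psi_l$. By that lemma and (F3), the average of the last term over $k,k'$ tends to $0$ as $n\to\infty$. Hence $\Tr(e\Psi_{l+1}(\varphi_L))\leq\varepsilon$ for all large $L$. Since $\Psi_{l+1}(1_{Z_\Theta})\in N$, we get $\tau(\Psi_{l+1}(1_{Z_\Theta}))\leq\varepsilon$. As $\varepsilon$ is arbitrary, $\Psi_{l+1}(1_{Z_\Theta})=0$.
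\end{proof}

\section{Couplings of product groups}\label{sec-coupling}

\subsection{Ergodic proper actions}

We first give a criterion for an algebra to be commutative.

\begin{prop}\label{prop-galois}
Let $\alpha$ be an action of a simple group $G$ on $(\cR,\Tr)$ such that $\Av_G(x)=\Tr(x)1$ for all $x\in\cR_+$. Suppose that a group $\Sigma$ of automorphisms of $\cR$ commutes with $\alpha$ and satisfies $\cR^\Sigma=\C$. Then $\cR\cong L^\infty(G)$, with $\alpha$ acting by left translations.
\end{prop}
\begin{proof}
Put $\cK=L^2(\cR)$. The first assumption shows that
$$W(x\otimes y)(g)=\alpha_g(x)y,\qquad W'(x\otimes y)(g)=y\alpha_g(x)\qquad(x,y\in\cR\cap\cK)$$
define isometries $\cK\otimes\cK\to L^2(G)\otimes\cK$. Let $\lambda,\rho$ be the left and right regular representations. Both $W$ and $W'$ intertwine
$$\alpha_k\otimes1\ \text{ with }\ \rho_k\otimes1,\qquad1\otimes\alpha_k\ \text{ with }\ \lambda_k\otimes\alpha_k,\qquad\sigma\otimes\sigma\ \text{ with }\ 1\otimes\sigma$$
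for $k\in G$ and $\sigma\in\Sigma$. Moreover $W$ commutes with $1\otimes r(a)$, and it intertwines $\ell(a)\otimes1$ with the field $g\mapsto\ell(\alpha_g(a))$. The same holds for $W'$ with $\ell$ and $r$ exchanged.

\begin{claim}
The maps $W,W'$ are unitaries, and $\Sigma'\subset\alpha(G)''$ in $\B(\cK)$.
\end{claim}
\begin{proof}
Since $\cR^\Sigma=\C$, an operator commuting with $1\otimes r(\cR)$ and $1\otimes\Sigma$ belongs to $\B(L^2(G))\otimes1$. Thus $WW^*=p\otimes1$. The projection $p$ commutes with $\rho(G)$ and with the functions $g\mapsto\omega(\alpha_g(a))$ for $a\in\cR$, $\omega\in\cR_*$. The action $\alpha$ is nontrivial because $G$ is noncompact, and so it is faithful. These functions therefore generate $L^\infty(G)$, and $p=1$. The same argument applies to $W'$.

Let $T\in\Sigma'$. Then $W(T\otimes1)W^*=T_0\otimes1$ for the same reason. This operator commutes with all $\lambda_k\otimes\alpha_k$, so $T_0\in\rho(G)''$. This means that $T\in\alpha(G)''$.
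\end{proof}

For $f\in L^\infty(G)$, put $P(f)=W^*(f\otimes1)W$ and $P'(f)=W'^*(f\otimes1)W'$. By the intertwining relations,
$$P(f)\in r(\cR)\ovt\ell(\cR),\qquad P'(f)\in\ell(\cR)\ovt r(\cR).$$
So $P$ and $P'$ commute and have a joint spectral measure on $G\times G$. Let $E$ be its image under $(g,g')\mapsto g'g^{-1}$. The unitaries $\alpha_k\otimes1$ translate both coordinates on the right, so they commute with $E$. Since $E$ also commutes with $P$, we get $WEW^*=1\otimes E_0$ for a spectral measure $E_0$ on $G$ acting on $\cK$. It commutes with $\Sigma$, so it takes values in $\alpha(G)''$ by the claim. The unitaries $1\otimes\alpha_k$ translate both coordinates on the left, so $E_0$ is covariant for conjugation. By Lemma \ref{lem-conj}, $E_0$ is concentrated at $1$. Hence $P=P'$.

Now $WW'^*$ commutes with $L^\infty(G)\otimes1$ and $\rho(G)\otimes1$, so it equals $1\otimes U$ for a unitary $U$. Thus $xy=U(yx)$ for all $x,y\in\cR\cap\cK$. Then $U(yzx)=xyz=U(zxy)$, and letting $z\to1$ gives $yx=xy$.

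So $\cR=L^\infty(X)$ for a $G$-space $X$. Since $W$ is unitary, $(g,x)\mapsto(g^{-1}x,x)$ is an isomorphism of measure spaces $G\times X\to X\times X$. Therefore the action on $X$ is essentially free and transitive.
\end{proof}

\subsection{Irreducible couplings}

Let $G=G_1\times\cdots\times G_m$ be as in Theorem A, and let $H=H_1\times\cdots\times H_m$ be a second copy of $G$. We write $G^\circ_j=\prod_{k\neq j}G_k$, and similarly $H_i^\circ$.

\begin{assum}\label{assum-coupling}\upshape
Let $\alpha$ and $\beta$ be commuting actions of $G$ and $H$ on $(\cQ,\Tr)$ with the following properties.
\begin{itemize}
\item (Finite covolume) Both actions are proper, and $\Tr^G$ and $\Tr^H$ are finite.
\item (Freeness) For some II$_1$ factor $R$ with trivial actions, there is a $G$-equivariant normal unital embedding $L^\infty(G)\to\cQ\ovt R$.
\item (Irreducibility) Each $H_i$ acts ergodically on $\cQ^G$, and each $G_j$ acts ergodically on $\cQ^H$.
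\end{itemize}
\end{assum}

\begin{thm}\label{thm-coupling}
Under Assumption \ref{assum-coupling}, there is a permutation $\sigma$ of $\{1,\dots,m\}$ such that
$$\cR_j:=\cQ^{G_j^\circ\times H_{\sigma(j)}^\circ}\cong L^\infty(G_j)\qquad\text{for every }j.$$
The group $G_j$ acts on $\cR_j$ by left translations, and $H_{\sigma(j)}$ acts by right translations through an isomorphism $H_{\sigma(j)}\to G_j$.
\end{thm}
\begin{proof}
Put $\cQ_j=\cQ^{G_j^\circ}$, with the trace $\Tr_j=\Tr^{G_j^\circ}$. Write $i\to j$ if $H_i$ fixes no nonzero vector in $L^2(\cQ_j)$. If $i\not\to j$, then taking a spectral projection gives a nonzero $H_i$-invariant projection $p_{ij}\in\cQ_j$ of finite trace. The operator $\Av_{G_j}(p_{ij})\in L^1(\cQ^G)$ is $H_i$-invariant, so it is a positive scalar $c_{ij}$.

\begin{claim}
The relation $\to$ is the graph of a bijection.
\end{claim}
\begin{proof}
Suppose that $i\not\to j$ for all $j$, and put $x=p_{i1}p_{i2}\cdots p_{im}$. Averaging successively over $G_1,\dots,G_m$ gives $\Av_G(x^*x)=\prod_jc_{ij}$. So $x^*x$ is nonzero, $H_i$-invariant and of finite trace. This is impossible, since $\Av_H(x^*x)$ would be integrable although $H_i$ is noncompact. Hence every $i$ has at least one arrow.

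Fix $j$ and a lattice $\Delta<G_j$. By freeness, the indicator function of a fundamental domain for $\Delta\backslash G_j$ gives a fundamental domain of finite trace for $\Delta$ in $\cQ_j\ovt R$. After rescaling the trace, Theorem \ref{thm-rank} applies to this algebra and gives
$$\sum_{i\to j}\rk_{\mathbb R}H_i\leq\rk_{\mathbb R}G_j.$$
Sum over $j$ and recall that $G$ and $H$ have the same rank. It follows that every $i$ has exactly one arrow and that all these inequalities are equalities. So every $j$ receives an arrow, and the claim follows.
\end{proof}

Define $\sigma$ by $\sigma(j)\to j$, and fix $j$. Let $p\in\cQ_j$ be a nonzero projection of finite trace, and let $i\neq\sigma(j)$. Then
$$\int_{G_j}\langle p,\alpha_g(p_{ij})\rangle\,dg=c_{ij}\Tr_j(p)>0.$$
So the orthogonal projection of $p$ onto the $H_i$-invariant vectors is nonzero. It is fixed by every $H_k$ that fixes $p$. Taking a spectral projection and repeating this for all $i\neq\sigma(j)$, we find a nonzero projection of finite trace in $\cR_j$.

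Since $m\geq2$, irreducibility shows that both $G_j$ and $H_{\sigma(j)}$ act ergodically on $\cR_j$. In particular $\Tr_j$ is semifinite on $\cR_j$, and $\Av_{G_j}$ is a constant multiple of it. Proposition \ref{prop-galois} gives $\cR_j\cong L^\infty(G_j)$. Automorphisms commuting with left translations are right translations, so $H_{\sigma(j)}$ acts through a continuous homomorphism to $G_j$. By ergodicity its image is dense. As both groups are simple, it is an isomorphism.
\end{proof}

\section{Application to rigidity of lattice factors}\label{sec-app}

\subsection{The coupling associated with an isomorphism}

Keep the setting of Theorem A. The groups $\Gamma$ and $\Lambda$ are ICC. By irreducibility, $\Gamma$ embeds as a dense subgroup of each $G/G_i$.

The isomorphism $\pi$ gives an $L\Gamma$-$L\Lambda$-bimodule $\cH$ on which the two algebras are mutual commutants. Its dimension is $t$ over $L\Gamma$ and $1/t$ over $L\Lambda$. Denote the left action by $M$, so that the right action is $M'$. The groups act on $\B(\cH)$ by $\Ad(u_\gamma)$ and by $\beta_\lambda=\Ad(r(v_\lambda^*))$. Embedding $\cH$ in a multiple of $\ell^2(\Gamma)$ or of $\ell^2(\Lambda)$ shows that both actions are proper, with $\Tr^\Gamma(1)=t$ and $\Tr^\Lambda(1)=1/t$. We induce to $G$:
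$$\cP=\{F\in L^\infty(G,\B(\cH))\mid F(\gamma g)=u_\gamma F(g)u_\gamma^*\},\qquad\Tr(F)=\int_{\Gamma\backslash G}\Tr(F(g))\,dg.$$
Here $G$ acts by $(\alpha_kF)(g)=F(gk)$, and $\Lambda$ acts pointwise. Both actions are proper, $\Tr^G$ and $\Tr^\Lambda$ are finite, and $\cP^G=M'$.

Put $\cV_n=(\cP^{\ovt n})^\Lambda$ for the diagonal action. It carries commuting actions of $n$ copies $G^{(1)},\dots,G^{(n)}$ of $G$. Any $n-1$ of them together act properly. Their fixed point algebra is $(M'^{\ovt(n-1)}\ovt\cP)^\Lambda$, and its trace is finite.

\begin{lem}\label{lem-erg}
For every $n\geq1$, each $G_i$ acts ergodically on $(M'^{\ovt n}\ovt\cP)^\Lambda$.
\end{lem}
\begin{proof}
Put $G'=G/G_i$. Call a vector $\xi$ in an isometric representation of $\Gamma$ \emph{continuous} if $\gamma_k\xi\to\xi$ whenever $\gamma_k\to1$ in $G'$.

\begin{claim}
Continuous elements of $L^1(M)$ are scalars.
\end{claim}
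\begin{proof}
Let $y$ be continuous, with a nonzero Fourier coefficient at $x\in\Gamma$. The Fourier coefficients of $y$ vanish at infinity. So $\gamma x\gamma^{-1}$ takes only finitely many values for $\gamma$ close to $1$ in $G'$. Since $\Gamma$ is dense in the connected group $G'$, the image of $x$ in $G'$ is central. Hence $x=1$.
\end{proof}

\begin{claim}
If $Z<\Lambda$ has infinite index, then no nonzero element of $\B(\cH)^Z$ is a continuous vector of $L^2(\B(\cH)^Z,\Tr^Z)$.
\end{claim}
\begin{proof}
The elements in question form a $*$-algebra $\cD_0$, and the action of $\Gamma$ on it extends to an $L^2$-continuous action of $G'$. Let $\cD$ be the weak closure of $\cD_0$. Its square integrable elements are exactly those of $\cD_0$. The map $\cT(x)=\sum_{\lambda\in\Lambda/Z}\beta_\lambda(x)$ is a $\Gamma$-equivariant trace preserving map into $L^1(M)$. By the first claim,
$$\cT(x)=t\Tr^Z(x)1\qquad\text{for all }x\in\cD_+\text{ of finite trace}.$$

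The map $\cT-\id$ is completely positive. So every nonzero projection of $\cD$ has trace at least $1/t$, and $\cD$ is a direct sum of type I factors. Let $(f_{ab})_{a,b\leq d}$ be matrix units in one summand, with $f_{11}$ minimal. Apply $\cT-\id$ entrywise to the positive matrix $[f_{ab}]$, whose norm is $d$. This gives $d\leq t\Tr^Z(f_{11})$. Hence each summand is finite dimensional.

The units of the summands form a discrete subset of $L^2$, so the connected group $G'$ fixes each of them. It acts trivially on each summand, because it has no nontrivial homomorphism to a compact group. Thus $\cD_0\subset M'$. For $x\in\cD_0$, apply the trace $\tau'$ of $M'$ to $\cT(x^*x)$. We get $[\Lambda:Z]\,\tau'(x^*x)<\infty$, so $x=0$.
\end{proof}

The algebra in the statement is induced from the action of $\Gamma$ on $N_n=(M'^{\ovt n}\ovt\B(\cH))^\Lambda$. Let $F$ be a $G_i$-invariant element. After convolving with a function in $C_c(G)$, we may assume that $F\colon G\to N_n$ is norm continuous. Then each value $X=F(g)$ is a continuous vector of $L^2(N_n)$.

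Expand $X$ in the group basis of $M'^{\ovt n}$. The coefficient at $(\lambda_1,\dots,\lambda_n)$ lies in $\B(\cH)^Z$, where $Z$ is the centralizer of the tuple. Taking this coefficient is $\Gamma$-equivariant and $L^2$-contractive, so the coefficient is continuous. Since $\Lambda$ is ICC, $Z$ has infinite index unless the tuple is trivial. By the two claims, $X$ is a scalar. So $F$ is a continuous scalar function on $\Gamma\backslash G/G_i$, and it is constant.
\end{proof}

The algebra $\cQ=\cV_2$, with the actions of $G^{(1)}$ and $G^{(2)}$, satisfies Assumption \ref{assum-coupling}. Only freeness remains to be checked. Let $R_0$ be a II$_1$ factor. Modules over the factor $L\Gamma\ovt R_0^{\rm op}$ are classified by their dimension, so $\cH\otimes L^2(R_0)$ is the tensor product of $\ell^2(\Gamma)$ with a right $R_0$-module. Hence $\B(\cH)\ovt R_0$ contains a projection $e$ whose $\Gamma$-translates sum to $1$. The formula
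$$\theta(\varphi)(g)=\sum_{\gamma\in\Gamma}\varphi(g^{-1}\gamma)\,u_\gamma eu_\gamma^*$$
embeds $L^\infty(G)$ equivariantly in $\cP\ovt R_0$. In the same way $\B(\cH)\ovt R_0$, and hence $\cP\ovt R_0$, contains a projection $f$ whose $\Lambda$-translates sum to $1$. Then $\varphi\mapsto\sum_\lambda\beta_\lambda(\theta(\varphi))\otimes\beta_\lambda(f)$ embeds $L^\infty(G)$ equivariantly in $\cQ\ovt R_0\ovt R_0$.

Theorem \ref{thm-coupling} now gives a permutation $\sigma$ and isomorphisms $P_j\colon L^\infty(G_j)\to\cR_j\subset\cP\ovt\cP$.

\subsection{A homomorphism into $G$}

We use leg numbering in $\cV_3$.

\begin{lem}\label{lem-legs}
For all $j$ and $k$, the algebras $\cR_j^{12}$ and $\cR_k^{13}$ commute. The same holds for $\cR_j^{13}$ and $\cR_k^{23}$.
\end{lem}
\begin{proof}
By symmetry it suffices to prove the first statement. Put
$$A=G_j^{(1)},\qquad B=G^{(2)}_{\sigma(j)},\qquad C=G^{(3)}_{\sigma(k)}.$$
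Let $\cW\subset\cV_3$ be the algebra fixed by all factors of $G^{(2)}\times G^{(3)}$ other than $B$ and $C$, with its canonical trace. It contains $\cR_j^{12}$, and $\cW^B$ contains $\cR_k^{13}$. The trace of $\cW^B$ restricts to a Haar measure on $\cR_k^{13}$. Lemma \ref{lem-free}, applied to $B$ and $P_j^{12}$, gives
$$L^2(\cW)=L^2(G_j)\otimes L^2(\cW^B).$$

Left and right multiplication by $P_j^{12}$ have a joint spectral measure on $G_j\times G_j$. Let $E$ be its image under $(g,g')\mapsto g'g^{-1}$. It commutes with $\ell(\cR_j^{12})$ and with $B$, so $E=1\otimes E_0$. The spectral measure $E_0$ is covariant for conjugation under $A$, and it commutes with $G_j^{(1)\circ}$ and $C$. We show that $E_0(\{1\})$ is the identity on $L^2(\cR_k^{13})$.

Suppose $k\neq j$. Then every $y\in L^2(\cR_k^{13})$ is $A$-invariant. So $\langle E_0(\cdot)y,y\rangle$ is a finite conjugation invariant measure, and item 1 of Lemma \ref{lem-conj} applies.

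Suppose $k=j$. The algebra of $G_j^{(1)\circ}$-invariant elements of $\cW^B$ contains $\cR_j^{13}$, and $C$ acts on it ergodically by Lemma \ref{lem-erg}. By Lemma \ref{lem-free}, it equals $\cR_j^{13}$. Hence $E_0$ preserves $L^2(\cR_j^{13})=L^2(G_j)$. On this space it commutes with the right regular representation, given by $C$. So it takes values in the von Neumann algebra of the left regular representation, given by $A$. Item 2 of Lemma \ref{lem-conj} applies.

Thus $x'xy=xyx'$ for all $x'\in\cR_j^{12}$ and all square integrable $x\in\cR_j^{12}$ and $y\in\cR_k^{13}$. Let $x\to1$.
\end{proof}

\begin{prop}\label{prop-spectral}
There are a homomorphism $\delta_0\colon\Lambda\to G$ and a spectral measure $Q$ on $G$, acting on $\cH$, such that
$$u_\gamma Q(B)u_\gamma^*=Q(\gamma B),\qquad\beta_\lambda(Q(B))=Q(B\delta_0(\lambda)^{-1})$$
for all $\gamma\in\Gamma$, $\lambda\in\Lambda$ and Borel sets $B\subset G$.
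\end{prop}
\begin{proof}
Let $\cA\subset\cP$ be generated by the slices $(\id\otimes\omega)(x)$, where $x\in\bigcup_j\cR_j$ and $\omega\in\cP_*$. Define $\cA_1$ in the same way from the slices $(\omega\otimes\id)(x)$. Both algebras are invariant under $G\times\Lambda$, and both are commutative by Lemma \ref{lem-legs}. Write $\cA=L^\infty(X)$ and $\cA_1=L^\infty(Y)$. All $\cR_j$ lie in $\cA\ovt\cA_1$, so the maps $P_j$ combine into a measurable map $\Phi\colon X\times Y\to G$. For an automorphism $\vartheta$ of $G$ and all $g,h\in G$, $\lambda\in\Lambda$, we have almost everywhere
$$\Phi(gx,hy)=g\,\Phi(x,y)\,\vartheta(h)^{-1},\qquad\Phi(\lambda x,\lambda y)=\Phi(x,y).$$

As in \cite{Fu99}, consider the map
$$\Xi(x,x',z,y)=\Phi(x,y)^{-1}\Phi(x,z)\Phi(x',z)^{-1}\Phi(x',y).$$
It is invariant under the diagonal action of $\Lambda$, and under $G$ acting on any one of $x,x',z$. The action of $G$ on $y$ conjugates it. So bounded functions of $\Xi$ lie in $(M'^{\ovt3}\ovt\cP)^\Lambda$, and the finite trace of this algebra gives a conjugation invariant measure on $G$. By Lemma \ref{lem-conj}, applied to each factor, $\Xi=1$.

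By Fubini's theorem, $\Phi(x,z)=\phi(x)\psi(z)$ almost everywhere for measurable maps $\phi\colon X\to G$ and $\psi\colon Y\to G$. The relations for $\Phi$ give $\phi(gx)=g\phi(x)$. They also show that $\phi(\lambda x)^{-1}\phi(x)=\psi(\lambda z)\psi(z)^{-1}$ is a constant $\delta_0(\lambda)$. Then $\delta_0$ is a homomorphism and $\phi(\lambda x)=\phi(x)\delta_0(\lambda)^{-1}$.

For $f\in C_0(G)$, the element $f\circ\phi\in\cP$ has a norm continuous $G$-orbit. It is therefore a continuous function $G\to\B(\cH)$. Let $\pi_0(f)$ be its value at $1$, so that its value at $g$ is $\pi_0(f(g^{-1}\,\cdot))$. Then $\pi_0$ is a $\Gamma\times\Lambda$-equivariant $*$-homomorphism. It is nondegenerate because $f\mapsto f\circ\phi$ is. Let $Q$ be its spectral measure.
\end{proof}

\subsection{Superrigidity}

\begin{proof}[Proof of Theorem A]
Let $F\subset G$ be a Borel fundamental domain for $\Gamma\backslash G$. The $\Gamma$-translates of the projection $Q(F)$ sum to $1$, so its rank is $\Tr^\Gamma(1)=t$. Hence $t$ is an integer, and $Q$ is atomic and carried by finitely many $\Gamma$-orbits.

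The kernel of $\delta_0$ preserves the finite dimensional space $Q(F)\cH$. Since $\cH$ is contained in a multiple of $\ell^2(\Lambda)$, this kernel is finite. It is trivial because $\Lambda$ is ICC. Thus $\Lambda$ permutes the atoms of $Q$ freely. A set of representatives for its orbits gives a projection whose $\Lambda$-translates sum to $1$. Its rank is $1/t$, so $t=1$.

It follows that the atoms have rank one and form a single orbit for each of the two groups. Let $g_0$ be an atom. Then $\Gamma g_0=g_0\delta_0(\Lambda)$, so $\delta(\lambda)=g_0\delta_0(\lambda)g_0^{-1}$ defines an isomorphism $\Lambda\to\Gamma$.

Now $\cH=L^2(L\Gamma)$, with $L\Lambda$ acting on the right through $\pi$. Let $w$ be a unit vector spanning $Q(\{g_0\})\cH$. The vectors $u_\gamma w$ are orthonormal, so $w$ is a unitary of $L\Gamma$. The relation
$$\beta_\lambda(Q(\{g_0\}))=Q(\{\delta(\lambda)^{-1}g_0\})$$
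says that $w\pi(v_\lambda)=\chi(\lambda)u_{\delta(\lambda)}w$ for some $\chi(\lambda)\in\mathbb T$. The map $\chi$ is multiplicative, and the proof is complete.
\end{proof}

\begin{rem}\upshape
We close by comparing these results with earlier work.
\begin{itemize}
\item For irreducible lattices in products of rank one groups, Drimbe, Hoff and Ioana proved that $L\Gamma$ is prime \cite{DHI19}. In higher rank, boundary methods have given proper proximality \cite{BIP21} and a noncommutative factor theorem \cite{BH23}. These results do not recover $\Gamma$ from $L\Gamma$. Limits of boundary functions such as our $\Psi_l$ go back to \cite{Oz04} and are also used in \cite{BIP21}.
\item For commutative $\cQ$, Theorem \ref{thm-coupling} belongs to the superrigidity theory of Zimmer, and our use of irreducibility follows Monod and Shalom \cite{MS06}. The passage from self-couplings to an arbitrary group $\Lambda$ is due to Furman \cite{Fu99}. The additional work here lies in Theorem \ref{thm-rank}, Proposition \ref{prop-galois} and Lemmas \ref{lem-erg} and \ref{lem-legs}.
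\item The unitary $W$ in Proposition \ref{prop-galois} is the Galois map of the theory of Galois objects \cite{DC11}. The statement is modelled on the theorem of Etingof and Gelaki that a twist of a finite group which is again a group comes from a normal abelian subgroup \cite{EG01}.
\item The assumption $m\geq2$ provides the ergodicity needed in Theorem \ref{thm-coupling}, and connectedness of the factors is used in Lemma \ref{lem-erg}. We make no claim about lattices in simple groups, or in products with a non-archimedean factor.
\end{itemize}
\end{rem}

\end{document}
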